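\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage[capitalise,nameinlink]{cleveref}

\declaretheorem[name=Theorem,numberwithin=section]{theorem}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\declaretheorem[name=Definition,sibling=theorem,style=definition]{definition}
\declaretheorem[name=Question,numbered=no]{question*}
\numberwithin{equation}{section}

\newcommand{\mdcut}{\textsc{Max-DiCut}}
\newcommand{\mkand}{\textsc{Max-}\ensuremath{k}\textsc{And}}
\newcommand{\msat}{\textsc{Max-Sat}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\gf}{g_{\mathrm{full}}}
\newcommand{\gp}{g_{\mathrm{part}}}
\newcommand{\eps}{\epsilon}

\title{Two-Pass Streaming Algorithms for Maximum Directed Cut:\\ Optimal Approximation in Logarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

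\begin{document}
\maketitle

\begin{abstract}
A streaming algorithm for \emph{maximum directed cut} (\mdcut) reads the edges of a directed graph in adversarial order and estimates the largest number of edges that leave a set of vertices. In logarithmic space, the optimal approximation ratio is $4/9$ with one pass and $1/2$ with sufficiently many passes. With two passes, the best known ratio is about $0.485$. It comes from \emph{oblivious algorithms}, which round each vertex according to its bias and which provably cannot reach $1/2$.

We show that two passes suffice: for every $\eps>0$, there is a two-pass, $O_\eps(\log n)$-space algorithm with ratio $1/2-\eps$, with no restriction on degrees. By known lower bounds, neither the ratio nor the number of passes can be improved in $n^{o(1)}$ space. The same method gives the optimal ratios $2^{1-k}-\eps$ for \mkand\ and $3/4-\eps$ for \msat. We apply an oblivious rule to the bias that remains after neighboring vertices cancel their biases against each other. Cancellation gives priority to later edges, so it can be simulated by looking only forward in the stream.
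\end{abstract}

\section{Introduction}

This paper determines how well two-pass, small-space streaming algorithms can approximate \mdcut\ and two other basic constraint satisfaction problems (CSPs). We begin informally; precise definitions are in \cref{sec:prelim}.

\subsection{Background: Passes, bias, and oblivious algorithms}

In \mdcut, we are given a directed multigraph on $n$ vertices and seek a set $S$ maximizing the number of edges from $S$ to its complement. A streaming algorithm sees the edges one at a time, in an order chosen by an adversary, and must estimate this maximum. For a single pass and small space, Chou, Golovnev, and Velusamy found the exact threshold.

\begin{theorem}[Prior bounds for one pass, \cite{CGV20}]\label{thm:one-pass}
For every $\eps>0$, \mdcut\ has a one-pass $(4/9-\eps)$-approximation in $O_\eps(\log n)$ space, while every one-pass $(4/9+\eps)$-approximation uses $\Omega(\sqrt n)$ space. Likewise, every one-pass $(\sqrt2/2+\eps)$-approximation for \msat\ uses $\Omega(\sqrt n)$ space.
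\end{theorem}

A second pass helps. The \emph{bias} of a vertex is its out-degree minus its in-degree, divided by its total degree. An \emph{oblivious algorithm}, in the sense of Feige and Jozeph \cite{FJ15}, puts each vertex in $S$ independently, with a probability given by a \emph{selection function} of its bias. Saxena, Singer, Sudan, and Velusamy \cite{SSSV23a} observed that the value of such an algorithm can be estimated by sampling edges in one pass and measuring the biases of their endpoints in another. The selection function of Hwang, Singer, and Velusamy \cite{HSV24} then gives the following.

\begin{theorem}[Prior upper bound for two passes, \cite{SSSV23a,HSV24}]
\mdcut\ has a two-pass $0.485$-approximation in $O(\log n)$ space.
\end{theorem}

This route cannot reach $1/2$: it is also shown in \cite{HSV24} that no selection function has ratio above $0.4955$. With more passes, however, the threshold is again known.

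\begin{theorem}[Prior bounds for many passes, \cite{SSSV25,FMW25a}]\label{thm:many-pass}
For every $\eps>0$, \mdcut\ has a $(1/2-\eps)$-approximation using $O_\eps(1)$ passes and $O_\eps(\log n)$ space, while every $p$-pass $(1/2+\eps)$-approximation uses $\Omega_\eps(n^{1/3}/p)$ space.
\end{theorem}

The algorithm in \cref{thm:many-pass} simulates a local algorithm round by round, and its number of passes grows without bound as $\eps\to0$. The known algorithms that reach $1/2-\eps$ in one or two adversarially ordered passes use $n^{1-\Omega_\eps(1)}$ space \cite{SSSV25,Vel25,ABFS26}. These works leave the following open.

\begin{question*}
What is the best ratio for \mdcut\ with two passes and logarithmic space? In logarithmic space, must the number of passes grow as the ratio approaches $1/2$?
\end{question*}

\subsection{Results}

We answer both parts. Throughout, $0<\eps<1/2$.

\begin{restatable}[New upper bound for directed cuts]{theorem}{thmdicut}\label{thm:dicut}
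\mdcut\ has a two-pass $(1/2-\eps)$-approximation in $2^{O(\eps^{-1}\log\eps^{-1})}\log n$ space.
\end{restatable}

By \cref{thm:one-pass,thm:many-pass}, an algorithm using $n^{o(1)}$ space cannot achieve this with one pass (when $\eps<1/18$), and cannot beat $1/2$ by a constant even with $n^{o(1)}$ passes.

\Cref{thm:dicut} is a special case of a result for \mkand, where each constraint is a conjunction of $k$ literals.

\begin{restatable}[New upper bound for conjunctions]{theorem}{thmkand}\label{thm:kand}
For every fixed $k\ge2$, \mkand\ has a two-pass $(2^{1-k}-\eps)$-approximation in $2^{O(\eps^{-1}\log\eps^{-1})}\log n$ space. The same holds for every Boolean CSP of arity $k$.
\end{restatable}

The method also handles disjunctions, with no bound on their length.

\begin{restatable}[New upper bound for disjunctions]{theorem}{thmsat}\label{thm:sat}
\msat\ has a two-pass $(3/4-\eps)$-approximation in $2^{O(\eps^{-1}\log\eps^{-1})}\log n$ space.
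\end{restatable}

The constants $2^{1-k}$ for \mkand\ and $3/4$ for \msat\ are optimal in $n^{o(1)}$ space and $n^{o(1)}$ passes, by a theorem of Fei, Minzer, and Wang \cite{FMW25b} (see \cref{app:lb}). Thus, for all three problems, passes after the second do not improve the ratio. We have not optimized the dependence of the space on $\eps$.

\subsection{Motivations and related work}

\paragraph{The streaming landscape.} \Cref{tab:known} compares \cref{thm:dicut} with earlier algorithms. For general CSPs, the guarantee of the basic linear program (LP) can be approached in logarithmic space with a number of passes depending on $\eps$ \cite{FMW25b}, or in one pass with $n^{1-\Omega_\eps(1)}$ space \cite{ABF26}. Our algorithms attain the worst-case ratio of this LP without approximating its value.

\begin{table}[h]
\centering
\begin{tabular}{cccc}
\textbf{Passes} & \textbf{Space} & \textbf{Ratio} & \textbf{Source}\\ \hline
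$1$ & $O_\eps(\log n)$ & $4/9-\eps$ & \cite{CGV20}\\
$1$ & $\widetilde O(\sqrt n)$ & $0.485$ & \cite{SSSV23b,HSV24}\\
$1$ & $n^{1-\Omega_\eps(1)}$ & $1/2-\eps$ & \cite{ABFS26}\\
$2$ & $O(\log n)$ & $0.485$ & \cite{SSSV23a,HSV24}\\
unbounded as $\eps\to0$ & $O_\eps(\log n)$ & $1/2-\eps$ & \cite{SSSV25}\\
$2$ & $O_\eps(\log n)$ & $1/2-\eps$ & \cref{thm:dicut}
\end{tabular}
\caption{Classical algorithms for \mdcut\ on adversarially ordered streams.}\label{tab:known}
\end{table}

\paragraph{Sources of the ideas.} From the work on oblivious algorithms \cite{FJ15,Sin23,HSV24} we take the plan of rounding by bias and reducing the analysis to finitely many types of constraints. Our rounding probabilities are those of Trevisan \cite{Tre98} and of Goemans and Williamson \cite{GW94}, applied to half-integral points. Matchings and flows were used offline to obtain ratio $1/2$ for \mdcut\ by Halperin and Zwick \cite{HZ01}, and ratio $3/4$ for \msat\ by Yannakakis \cite{Yan94}. Our cancellation procedure is a sampled relative of the truncated Gale--Shapley algorithm of Flor\'een, Kaski, Polishchuk, and Suomela \cite{FKPS10}. Judging a stream item by the items that follow it goes back to Alon, Matias, and Szegedy \cite{AMS99}, and was used for matchings in \cite{CJMM17,MV18}. The new point is that the entire recursion needed for the optimal ratio can be made to look forward in time, and so can be sampled in one pass before any bias is known.

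\subsection{Structure of rest of the paper}

\Cref{sec:prelim} defines the problems and an auxiliary problem on \emph{link streams}. \Cref{sec:core} solves the auxiliary problem in two passes. \Cref{sec:kand} deduces \cref{thm:dicut,thm:kand}, and \cref{sec:sat} deduces \cref{thm:sat}. \Cref{app:lb} recalls the matching lower bounds.

\section{Preliminaries}\label{sec:prelim}

We write $t^+=\max(t,0)$. Inequalities between vectors are coordinatewise.

\subsection{CSPs and streaming algorithms}

\begin{definition}[Instances]
A \emph{literal} is a pair $(v,c)\in[n]\times\{\pm1\}$. It is true under $\sigma\in\{\pm1\}^n$ if $c\sigma_v=1$. An instance of \mkand\ is a list of $m$ conjunctions, each of $k$ literals. An instance of \msat\ is a list of $m$ nonempty disjunctions of literals. The variables within a constraint are distinct, and constraints may repeat. We write $\opt$ for the largest number of constraints satisfied by one assignment.
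\end{definition}

\mdcut\ is the case of \mkand\ with $k=2$ in which an edge $u\to v$ is the conjunction of $(u,+1)$ and $(v,-1)$. As usual, we assume $m\le n^{O(1)}$.

\begin{definition}[Approximation]
A \emph{$p$-pass $\alpha$-approximation} reads the list $p$ times and, for every instance and order, outputs a number in $[\alpha\cdot\opt,\opt]$ with probability at least $2/3$. Space is measured in bits.
\end{definition}

\subsection{Link streams}

\begin{definition}[Link streams]
A \emph{link stream} on $[n]$ is a sequence of items of two kinds: \emph{updates} $(v,c)$ with $c\in\{\pm1\}$, and \emph{links} $(u,v,s)$ with $u\ne v$ and $s\in\{\pm1\}$. The \emph{surplus} $b_v$ is the sum of $c$ over all updates $(v,c)$.
\end{definition}

The surplus plays the role of an unnormalized bias.

\begin{definition}[Score]
A vector $z\in\{-1,0,1\}^n$ \emph{violates} the link $(u,v,s)$ if $sz_uz_v=1$. Its \emph{score} is
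\[
g(z)=\sum_v b_vz_v-2\cdot\#\{\text{links violated by }z\}.
\]
Let $\gf$ be the maximum score over $\{\pm1\}^n$, and $\gp$ the maximum score over $\{-1,0,1\}^n$.
\end{definition}

Clearly $\gf\le\gp$. In each application, $\gf$ will bound $\opt$ from above, and $\gp$ will bound it from below through an oblivious rounding. It therefore suffices to output any number between the two.

\begin{restatable}[Two-pass cancellation]{theorem}{thmcore}\label{thm:core}
For $0<\delta<1/2$, there is a two-pass algorithm which, given a link stream with $N$ items, uses $2^{O(\delta^{-1}\log\delta^{-1})}\log(nN)$ space and with probability at least $9/10$ outputs a number $R$ with
\[
\gf-\delta N\le R\le\gp+\delta N.
\]
\end{restatable}

\section{Cancelling bias in two passes (\cref{thm:core})}\label{sec:core}

This section proves our main technical result:

\thmcore*

\subsection{Methodology}

This subsection gives intuition and is not used in the proofs.

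In the four-vertex hard instance of \cite{HSV24}, two vertices of the same positive bias are joined by edges. An oblivious algorithm must treat them alike, although an optimal cut separates them. Their surpluses differ, however. If we subtract equal amounts from both until one reaches zero, the remainders tell them apart.

In general, start with $z_v=\operatorname{sgn}(b_v)$ and let each violated link cancel up to one unit of $|b_v|$ at both of its ends, until no further cancellation is possible. The total remaining surplus is at least $\gf$, by weak duality. It is at most $\gp$, as one sees by setting $z_v=0$ at the exhausted vertices. This holds for \emph{every} order of cancellation.

We choose the reverse of the stream order. What happens at a link then depends only on later links and on surpluses. The first pass can sample later links recursively, and the second can measure the surpluses. Chains of dependence may still be long and degrees large, so we use a truncated, sampled version of this process.

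\subsection{Offers}

Fix the parameters
\[
\eta=\delta/28,\qquad K=\lceil\eta^{-2}\ln(1/\eta)\rceil,\qquad H=\lceil1/\eta\rceil,\qquad h=2H-1.
\]
Number the links $1,\dots,M$ in order of arrival. Let $E_v$ be the set of links at $v$, and put $d_v=|E_v|$ and $B_v=|b_v|$. Thus $\sum_vd_v=2M$.

Repeating every item $H$ times multiplies $g$ and $N$ by $H$. The algorithm can do this on the fly and divide its output by $H$. We may therefore assume that
\begin{equation}\label{eq:deg}
\eta d_v\ge1\quad\text{whenever }d_v>0.
\end{equation}

Let $\zeta_v=\operatorname{sgn}(b_v)\in\{-1,0,1\}$, and call a link \emph{live} if $\zeta$ violates it. A \emph{half-link} is a pair $(v,e)$ with $e\in E_v$.

\begin{definition}[Offers]
An \emph{offer vector} $x$ assigns a number $x_{v,e}\in[0,1]$ to each half-link, with $x_{v,e}=0$ unless $e$ is live. If $u$ is the other endpoint of $e$, we write $\bar x_{v,e}=x_{u,e}$ for the offer that $v$ receives along $e$. Put
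\[
S_v(x)=\sum_{f\in E_v}\bar x_{v,f},\qquad
S_{v,e}(x)=\sum_{f\in E_v,\ f>e}\bar x_{v,f},\qquad
n_{v,e}=|\{f\in E_v:f>e\}|.
\]
\end{definition}

A vertex should make an offer along $e$ if the offers it receives on later links do not exhaust its surplus. We build the sampling noise into the definition of this rule, so that errors do not accumulate through the recursion.

\begin{definition}[Response]
For an offer vector $x$, let
\[
\widehat S_{v,e}(x)\sim\frac{n_{v,e}}{K}\cdot\mathrm{Binomial}\Bigl(K,\frac{S_{v,e}(x)}{n_{v,e}}\Bigr),
\]
with $\widehat S_{v,e}(x)=0$ if $n_{v,e}=0$. The offer vector $Tx$ is given on live links by $(Tx)_{v,e}=\Pr[\widehat S_{v,e}(x)<B_v]$.
\end{definition}

The map $T$ is deterministic. It reverses order: $x\le x'$ implies $Tx\ge Tx'$. Since $n_{v,e}\le d_v$ and $e^{-2K\eta^2}\le\eta$, Hoeffding's inequality gives, for every live link $e\in E_v$,
\begin{equation}\label{eq:threshold}
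\begin{aligned}
S_{v,e}(x)\le B_v-\eta d_v&\ \Longrightarrow\ (Tx)_{v,e}\ge1-\eta,\\
S_{v,e}(x)\ge B_v+\eta d_v&\ \Longrightarrow\ (Tx)_{v,e}\le\eta.
\end{aligned}
\end{equation}
Define the \emph{load} of $v$ and the total \emph{remainder} by
\[
\Lambda_v(x)=\sum_{e\in E_v}(Tx)_{v,e}\,\bar x_{v,e},\qquad
\rho(x)=\sum_v\bigl(B_v-S_v(x)\bigr)^+ .
\]

\begin{lemma}[Loads]\label{lem:load}
For every offer vector $x$ and every vertex $v$,
\[
\bigl|\Lambda_v(x)-\min\{B_v,S_v(x)\}\bigr|\le3\eta d_v.
\]
\end{lemma}

\begin{proof}
If $d_v=0$, both terms vanish. Suppose $d_v>0$, and drop $x$ from the notation. List $E_v$ from last to first. Then $S_{v,e}$ is the sum of the numbers $\bar x_{v,f}\in[0,1]$ listed before $e$.

Let $A(\theta)$ be the sum of $\bar x_{v,e}$ over the links with $S_{v,e}<\theta$. These links form an initial segment of the list. Either the segment is the whole list, or $A(\theta)=S_{v,e}\ge\theta$ for the first link $e$ outside it. Hence $A(\theta)\ge\min\{\theta,S_v\}$. For $\theta>0$, looking at the last link of the segment gives $A(\theta)\le\min\{\theta+1,S_v\}$.

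Links that are not live contribute nothing to these sums. By \eqref{eq:threshold} and $S_v\le d_v$,
\[
A(B_v-\eta d_v)-\eta d_v\le\Lambda_v\le A(B_v+\eta d_v)+\eta d_v.
\]
The left side is at least $\min\{B_v,S_v\}-2\eta d_v$. By \eqref{eq:deg}, the right side is at most $\min\{B_v,S_v\}+3\eta d_v$.
\end{proof}

Now let $x^0=0$ and $x^{t+1}=Tx^t$. Applying $T$ repeatedly to the inequalities $x^0\le x^2$ and $x^0\le x^1$ shows that
\begin{equation}\label{eq:monotone}
x^0\le x^2\le x^4\le\cdots,\qquad x^1\ge x^3\ge x^5\ge\cdots,\qquad x^{t+1}\le x^t\ \text{ for odd }t.
\end{equation}
We will not need the even and odd iterates to be close to each other.

\subsection{Bounds on the remainder}

\begin{lemma}[Upper bound]\label{lem:upper}
$\rho(x^h)\le\gp+4\eta M$.
\end{lemma}

\begin{proof}
Write $x=x^h$. Since $h$ is odd, $x\ge Tx$ by \eqref{eq:monotone}. Let
\[
U=\{v:S_v(x)\le B_v-\eta d_v\},
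\]
and let $z$ equal $\zeta$ on $U$ and $0$ elsewhere. For $v\in U$ and live $e\in E_v$, we have $S_{v,e}(x)\le S_v(x)$, so \eqref{eq:threshold} gives $x_{v,e}\ge(Tx)_{v,e}\ge1-\eta$.

The links violated by $z$ are exactly the live links with both ends in $U$. Each contributes at least $2-2\eta$ to $\sum_{v\in U}S_v(x)$. Therefore
\[
\sum_{v\in U}\bigl(B_v-S_v(x)\bigr)\le g(z)+2\eta M.
\]
Each $v\notin U$ contributes at most $\eta d_v$ to $\rho(x)$, for a further total of at most $2\eta M$.
\end{proof}

\begin{lemma}[Weak duality]\label{lem:dual}
Let $y\in[0,1]^M$ be supported on live links, and put $\ell_v=\sum_{e\in E_v}y_e$. Then $\gf\le\sum_v|B_v-\ell_v|$.
\end{lemma}

\begin{proof}
Fix $\sigma\in\{\pm1\}^n$ and put $w_v=\zeta_v\sigma_v$. Then
\[
\sum_vb_v\sigma_v=\sum_vB_vw_v=\sum_v(B_v-\ell_v)w_v+\sum_{e=(u,v,s)}y_e(w_u+w_v).
\]
The first sum on the right is at most $\sum_v|B_v-\ell_v|$. For a live link, $s=\zeta_u\zeta_v$, so $w_u,w_v\in\{\pm1\}$ and $w_uw_v=s\sigma_u\sigma_v$. Its term in the second sum is thus $0$ unless $\sigma$ violates it, and is always at most $2$. Subtracting twice the number of violated links proves the claim.
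\end{proof}

\begin{lemma}[Lower bound]\label{lem:lower}
$\rho(x^h)\ge\gf-20\eta M$.
\end{lemma}

\begin{proof}
The even iterates increase and have $2M$ coordinates in $[0,1]$. Hence some $0\le i<H$ satisfies $\|x^{2i+2}-x^{2i}\|_1\le2M/H\le2\eta M$. Put $p=x^{2i}$ and $q=x^{2i+1}$, so that
\begin{equation}\label{eq:period}
q=Tp,\qquad p\le Tq,\qquad\|Tq-p\|_1\le2\eta M.
\end{equation}
For a link $e$ with endpoints $u,v$, define
\[
y_e=\tfrac12\bigl(p_{u,e}\,q_{v,e}+q_{u,e}\,p_{v,e}\bigr)\in[0,1].
\]
This vector is supported on live links. Let $\ell_v=\sum_{e\in E_v}y_e$.

First, no vertex is overloaded by much. By \eqref{eq:period} and \cref{lem:load},
\[
\ell_v=\frac12\sum_{e\in E_v}q_{v,e}\,\bar p_{v,e}+\frac12\sum_{e\in E_v}p_{v,e}\,\bar q_{v,e}
\le\frac{\Lambda_v(p)+\Lambda_v(q)}2\le B_v+3\eta d_v.
\]
Second, the total load is large. Again by \eqref{eq:period} and \cref{lem:load},
\[
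\sum_v\ell_v=2\sum_ey_e=\sum_{(v,e)}p_{v,e}\,\bar q_{v,e}
\ge\sum_v\Lambda_v(q)-2\eta M\ge\sum_v\min\{B_v,S_v(q)\}-8\eta M.
\]
Combining the two estimates with \cref{lem:dual} gives
\[
\gf\le\sum_v(B_v-\ell_v)+2\sum_v(\ell_v-B_v)^+\le\rho(q)+8\eta M+12\eta M.
\]
Finally, $x^h\le q$ by \eqref{eq:monotone}, so $\rho(q)\le\rho(x^h)$.
\end{proof}

The definition of $\rho$ involves all links at a vertex, including those that pass before we know to watch that vertex. So we estimate instead
\begin{equation}\label{eq:target}
R^*=\sum_vB_v-\sum_v\Lambda_v(x^h)=\sum_vB_v-\sum_{(v,e)}x^{h+1}_{v,e}\,\bar x^h_{v,e}.
\end{equation}
By \cref{lem:load}, $|R^*-\rho(x^h)|\le6\eta M$. Together with \cref{lem:upper,lem:lower}, this yields
\begin{equation}\label{eq:sandwich}
\gf-26\eta M\le R^*\le\gp+10\eta M.
\end{equation}

\subsection{The streaming implementation}

\begin{definition}[Forward trees]
A \emph{forward tree} of depth $t$ for $(v,e)$ is the following random tree. Its root records $v$ and the link $e$, including both endpoints and the sign. If $t\ge1$, the root also records $n_{v,e}$, and if $n_{v,e}>0$ it has $K$ independent subtrees. Each subtree is drawn by choosing $f$ uniformly from $\{f\in E_v:f>e\}$ and drawing a forward tree of depth $t-1$ for $(u,f)$, where $u$ is the other endpoint of $f$.

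The \emph{bit} of a tree of depth $0$ is $0$. For $t\ge1$, the bit is $1$ exactly when $e$ is live and
\[
\frac{n_{v,e}}K\cdot(\text{sum of the bits of the subtrees})<B_v.
\]
\end{definition}

The law of a forward tree does not depend on the surpluses. They are needed only to compute its bit.

\begin{lemma}[Bits]\label{lem:bit}
The bit of a forward tree of depth $t$ for $(v,e)$ has expectation $x^t_{v,e}$.
\end{lemma}

\begin{proof}
We use induction on $t$. The case $t=0$ and the case where $e$ is not live are immediate. Otherwise, the subtrees (if any) have independent bits, each with mean $S_{v,e}(x^{t-1})/n_{v,e}$. The number compared with $B_v$ therefore has the law of $\widehat S_{v,e}(x^{t-1})$.
\end{proof}

\begin{lemma}[Sampling]\label{lem:sample}
A forward tree of depth $t$ for $(v,e)$ can be drawn by reading only the items after $e$, once, while storing $O(K^t)$ nodes.
\end{lemma}

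\begin{proof}
We nest reservoir sampling \cite{Vit85}. For $t=0$ there is nothing to do. For $t\ge1$, keep a counter $j$, initially $0$, and $K$ initially empty slots. Each nonempty slot runs a sampler of depth $t-1$ with its own random bits.

When a link $f$ arrives, first pass it to the samplers currently in the slots. Then, if $f\in E_v$, increment $j$. In that case each slot, independently and with probability $1/j$, discards its contents and starts a new sampler for $(u,f)$, where $u$ is the other endpoint of $f$.

At the end $j=n_{v,e}$, and the links last chosen by the slots are independent and uniform among the later links at $v$. The replacement decisions are independent of the random bits used inside the slots. Given these decisions, each surviving sampler has read exactly the items after its own link, so by induction it holds a correctly distributed subtree. At most $1+K+\dots+K^t$ nodes exist at any time.
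\end{proof}

\begin{proof}[Proof of \cref{thm:core}]
Run $\lceil2\eta^{-2}\rceil$ independent copies of the following experiment in parallel.

\medskip\noindent\emph{First pass.} Count the $M$ links and the $N-M$ updates. By reservoir sampling, choose a uniform update, and let $w$ be its vertex. Also choose a uniform link $e$ and a uniform ordering $(v,u)$ of its endpoints. Using \cref{lem:sample}, draw independent forward trees of depth $h+1$ for $(v,e)$ and of depth $h$ for $(u,e)$. Restart both trees whenever the reservoir replaces $e$.

\medskip\noindent\emph{Second pass.} Compute the surplus of $w$ and of every endpoint of a stored link. Count the number $t_w$ of updates at $w$. Let $X=B_w/t_w$, and let $Y$ be the product of the bits of the two trees.

\medskip
Both $X$ and $Y$ lie in $[0,1]$. By the choice of $w$ and by \cref{lem:bit},
\[
(N-M)\,\mathbb E[X]=\sum_vB_v,\qquad2M\,\mathbb E[Y]=\sum_{(v,e)}x^{h+1}_{v,e}\,\bar x^h_{v,e}.
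\]
(If there are no updates or no links, set the corresponding variable to $0$.) Output $R=(N-M)\overline X-2M\overline Y$, where $\overline X$ and $\overline Y$ are the averages over the copies.

By Hoeffding's inequality, both averages are within $\eta$ of their means with probability at least $1-4e^{-4}>9/10$. In that event, \eqref{eq:target} gives $|R-R^*|\le2\eta N$. The required bounds follow from \eqref{eq:sandwich} and $28\eta=\delta$.

The algorithm stores $O(\eta^{-2}K^{h+1})=2^{O(\delta^{-1}\log\delta^{-1})}$ nodes. Each consists of a constant number of vertex names and counters.
\end{proof}

\section{Directed cuts and conjunctions (\cref{thm:dicut,thm:kand})}\label{sec:kand}

We now prove:

\thmkand*

Convert the instance into a link stream as it arrives. For a conjunction of $(v_1,c_1),\dots,(v_k,c_k)$, emit $k$ copies of each update $(v_i,c_i)$, and one link $(v_i,v_j,-c_ic_j)$ for each $i<j$. This produces $N\le2k^2m$ items.

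\begin{lemma}\label{lem:kand}
We have $2\,\opt\le m+\gf/k^2$ and $m+\gp/k^2\le2^k\,\opt$.
\end{lemma}

\begin{proof}
Fix $z\in\{-1,0,1\}^n$. For a given conjunction, let $P$ and $F$ count the indices $i$ with $c_iz_{v_i}=1$ and $c_iz_{v_i}=-1$, respectively. Its updates contribute $k(P-F)$ to $g(z)$, and exactly $PF$ of its links are violated. Hence $m+g(z)/k^2$ is the sum over all conjunctions of
\[
\varphi=1+\frac{P-F}k-\frac{2PF}{k^2}.
\]

If $z\in\{\pm1\}^n$, then $F=k-P$ and $\varphi=2(P/k)^2$. This is nonnegative, and equals $2$ when the conjunction is satisfied. Taking $z$ to be an optimal assignment proves the first inequality.

For general $z$, set each $\sigma_v=1$ independently with probability $\frac12+\frac{z_v}{2k}$. By Bernoulli's inequality,
\[
2^k\Pr[\text{the conjunction is satisfied}]=\Bigl(1+\frac1k\Bigr)^P\Bigl(1-\frac1k\Bigr)^F\ge\Bigl(1+\frac Pk\Bigr)\Bigl(1-\frac Fk\Bigr)\ge\varphi.
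\]
Summing over conjunctions and maximizing over $z$ proves the second inequality.
\end{proof}

\begin{proof}[Proof of \cref{thm:kand}]
Apply \cref{thm:core} with $\delta=\eps/4$, and output
\[
W=2^{-k}\bigl(m+R/k^2-2\delta m\bigr).
\]
Suppose $R$ satisfies its guarantee. Since $\delta N/k^2\le2\delta m$, \cref{lem:kand} gives
\[
2^{1-k}\,\opt-4\delta\cdot2^{-k}m\le W\le\opt.
\]
A uniformly random assignment shows that $\opt\ge2^{-k}m$. Thus $W\ge(2^{1-k}-\eps)\,\opt$.

For a general Boolean CSP of arity $k$, replace each constraint by one conjunction for each of its satisfying assignments. At most one of these conjunctions holds at a time, so the number of satisfied constraints is unchanged under every assignment.
\end{proof}

Taking $k=2$ proves \cref{thm:dicut}. In that case the links are the edges of the graph, and $b_v$ is twice the out-degree of $v$ minus twice its in-degree. The cut witnessing the estimate comes from the selection function with values $\frac14,\frac12,\frac34$. It is applied to the sign of $b_v$ on the set $U$ of \cref{lem:upper}, and to $0$ elsewhere.

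\section{Disjunctions (\cref{thm:sat})}\label{sec:sat}

Finally, we prove:

\thmsat*

We use the following constants, which depend on the length $r$ of a clause.
\begin{center}
\begin{tabular}{c|ccccc}
$r$ & $1$ & $2$ & $3$ & $4$ & $\ge5$\\ \hline
$\alpha_r$ & $1/2$ & $1$ & $7/6$ & $11/10$ & $1$\\
$\lambda_r$ & $60$ & $20$ & $10$ & $6$ & $0$\\
$\mu_r$ & $0$ & $5$ & $5$ & $0$ & $0$
\end{tabular}
\end{center}
For a clause with literals $(v_1,c_1),\dots,(v_r,c_r)$, emit $\lambda_r$ copies of each update $(v_i,c_i)$, and $\mu_r$ copies of the link $(v_i,v_j,c_ic_j)$ for each $i<j$. This produces $N\le60m$ items. Clauses of length at least five emit nothing and need not be stored. Also maintain the sum $A$ of $\alpha_r$ over all clauses.

\begin{lemma}\label{lem:sat}
We have $\opt\le A+\gf/120$ and $\frac34(A+\gp/120)\le\opt$.
\end{lemma}

\begin{proof}
Fix $z\in\{-1,0,1\}^n$, and define $P$ and $F$ for each clause as in \cref{lem:kand}. Then $A+g(z)/120$ is the sum over all clauses of
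\[
\varphi=\alpha_r+\frac{\lambda_r}{120}(P-F)-\frac{\mu_r}{60}\left(\binom P2+\binom F2\right).
\]
If each $\sigma_v$ is set to $1$ independently with probability $\frac12+\frac{z_v}4$, the clause is satisfied with probability
\[
\pi=1-2^{-r}(1/2)^P(3/2)^F.
\]
As before, it suffices to check two properties:
\begin{enumerate}
\item[(a)] If $P+F=r$, then $\varphi\ge0$, and $\varphi\ge1$ when $P\ge1$.
\item[(b)] For all $P,F$ with $P+F\le r$, we have $\frac34\varphi\le\pi$.
\end{enumerate}
Write $D=P-F$.

\paragraph{Case 1: $r=1$.} Here $\varphi=(1+D)/2$, which gives (a). Also $\pi-\frac34\varphi=(1-D)/8\ge0$.

\paragraph{Case 2: $r=2$.} For $(P,F)=(2,0),(1,1),(0,2)$, we get $\varphi=\frac54,1,\frac7{12}$, which gives (a). With $a_i=c_iz_{v_i}$, property (b) follows from
\[
\tfrac34\varphi=\tfrac34+\tfrac D8-\tfrac1{16}(a_1a_2)^+\le\tfrac34+\tfrac D8-\tfrac1{16}a_1a_2=\pi.
\]

\paragraph{Case 3: $r=3$.} Property (b) says that $48\varphi\le64\pi$. The ten possibilities are:
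\begin{center}
\small
\begin{tabular}{c|cccccccccc}
$(P,F)$ & $(0,0)$ & $(1,0)$ & $(0,1)$ & $(2,0)$ & $(1,1)$ & $(0,2)$ & $(3,0)$ & $(2,1)$ & $(1,2)$ & $(0,3)$\\ \hline
$48\varphi$ & $56$ & $60$ & $52$ & $60$ & $56$ & $44$ & $56$ & $56$ & $48$ & $32$\\
$64\pi$ & $56$ & $60$ & $52$ & $62$ & $58$ & $46$ & $63$ & $61$ & $55$ & $37$
\end{tabular}
\end{center}
The last four columns also give (a).

\paragraph{Case 4: $r=4$.} Here $\varphi=(22+D)/20>0$. If $P+F=4$ and $P\ge1$, then $D\ge-2$, which gives (a). Since $(1/2)^P(3/2)^F\le(3/2)^{-D}$, property (b) follows from
\[
(3/2)^{-D}\le(14-3D)/5\qquad\text{for }-4\le D\le4.
\]
By convexity it is enough to check the endpoints, where $81/16\le26/5$ and $16/81\le2/5$.

\paragraph{Case 5: $r\ge5$.} Here $\varphi=1$ and $\pi\ge1-(3/4)^5>3/4$.
\end{proof}

\begin{proof}[Proof of \cref{thm:sat}]
Apply \cref{thm:core} with $\delta=\eps/2$, and output $W=\frac34(A+R/120-\delta m/2)$. Since $\delta N/120\le\delta m/2$, \cref{lem:sat} gives
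\[
\tfrac34(\opt-\delta m)\le W\le\opt
\]
whenever $R$ satisfies its guarantee. As $\opt\ge m/2$, we conclude that $W\ge(3/4-\eps)\,\opt$.
\end{proof}

\appendix
\section{Recap: The multi-pass lower bounds of \cite{FMW25b}}\label{app:lb}

For completeness, we explain why the constants in \cref{thm:kand,thm:sat} cannot be improved. Nothing in this appendix is new.

The \emph{basic LP} of an instance chooses a distribution for each variable, and a local distribution for each constraint with those marginals. It maximizes the average probability that a constraint is satisfied.

\begin{theorem}[Prior lower bound for general CSPs, \cite{FMW25b}]
Fix a finite family of predicates, and suppose that some instance has $\opt/m=s$ and basic LP value at least $c>0$. For every $\eps>0$, every $p$-pass $(s/c+\eps)$-approximation for the corresponding CSP on $n$ variables uses $\Omega(n^{1/3}/p)$ space. The implied constant depends on the instance and on $\eps$.
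\end{theorem}

For \mkand, take all $2^k$ conjunctions on $k$ variables, so that $s=2^{-k}$. Give every variable the uniform distribution, and give each conjunction the uniform distribution on its satisfying assignment and the opposite assignment. This shows that we may take $c=1/2$, so $s/c=2^{1-k}$.

For \msat, take all four clauses of length two on two variables, so that $s=3/4$. Give each clause the uniform distribution on the two assignments that make exactly one of its literals true. The marginals are uniform, so we may take $c=1$.

\end{document}
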